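# Logarithmic stability for the fractional anisotropic Calderón problem and for Gel'fand's inverse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that local measurements for $(-\Delta_g)^s+V$, with $V$ unknown outside the observation set, determine a closed Riemannian manifold of bounded geometry with a logarithmic modulus of continuity. This is optimal up to the exponent. We also improve the stability of Gel'fand's inverse interior spectral problem from double logarithmic to logarithmic. The main tool is a unique continuation estimate for waves whose loss is polynomial in the distance to the light cone.

## 1. Introduction

Fix $n\ge2$, $K,D>0$ and $0<20\rho\le\min(1,K^{-1/2})$. Let $\mathcal M$ be the class of pointed, closed, connected, smooth Riemannian $n$-manifolds $(M,g,p)$ with
$$|\sec|\le K,\qquad \operatorname{inj}\ge20\rho,\qquad \operatorname{diam}\le D .$$
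Put $L=-\Delta_g$. For $a\le20\rho$, a choice of normal coordinates identifies $B(p,a)$ with the Euclidean ball $B_a$. Measurements are made on $O=B_{10\rho}$.

We write $d_{GH}$ for the pointed Gromov–Hausdorff distance: half the infimal distortion of a correspondence containing the pair of base points. It dominates the unpointed distance.

### Previous results

*The fractional problem.* Feizmohammadi, Ghosh, Krupchyk and Uhlmann [FGKU] proved that local data for $L^s$ determine $(M,g)$. Feizmohammadi, Krupchyk and Uhlmann [FKU] recently proved uniqueness for $L^s+V$. Baers and Rüland [BR] obtained stability for isotropic leading coefficients, and instability results appear in [BCR]. I know of no stability estimate for general metrics, even without a potential.

*Gel'fand's problem.* Uniqueness goes back to Belishev–Kurylev [BK] and Tataru [Ta]. A non-explicit modulus of continuity was found in [AKKLT]. Hölder estimates are known for wave data under hypotheses such as simplicity [SU]. Without such hypotheses, the best modulus I know of is $(\log|\log\varepsilon|)^{-\sigma}$. It is due to Bosi, Kurylev and Lassas [BKL], and to Burago, Ivanov, Lassas and Lu [BILL] for boundary data.

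The second logarithm comes from unique continuation for waves. This is logarithmically stable on compact subsets of the double cone [LL]. At distance $\delta$ from its boundary, however, the known constants are exponential in a power of $1/\delta$ [BKL, BILL, FO].

### New results

Throughout, $0<\varepsilon<1/2$.

**Theorem 1.** Let $0<s<1$ and $C_0\ge2$.

(a) There are $C,\sigma>0$, depending only on $n,K,D,\rho,s,C_0$, with the following property. Let $M_1,M_2\in\mathcal M$ and $V_j\in L^\infty(M_j;\mathbb C)$, with $g_1=g_2$ and $V_1=V_2$ on $O$. Suppose $G_j=(L_j^s+V_j)^{-1}$ exists on $L^2(M_j)$ and $\|V_j\|_\infty+\|G_j\|\le C_0$. If
$$\|G_1f-G_2f\|_{L^2(O)}\le\varepsilon\|f\|\qquad\text{for all }f\in L^2(O),$$
then
$$d_{GH}(M_1,M_2)\le C|\log\varepsilon|^{-\sigma}.\tag{1}$$

(b) For suitable $K,D,\rho$, and $V_j\equiv1$, estimate (1) is false for every $\sigma>4n+2$.

**Theorem 2.** Let $M_1,M_2\in\mathcal M$; the metrics need not agree on $O$. Then (1) holds, with $C,\sigma$ depending only on $n,K,D,\rho$, under either of these hypotheses.

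(i) The eigenvalues, and some orthonormal bases of eigenfunctions, satisfy
$$\Big|\sqrt{\lambda_k^1}-\sqrt{\lambda_k^2}\Big|+\|\phi_k^1-\phi_k^2\|_{L^2(O)}\le\varepsilon\qquad(0\le k\le1/\varepsilon).$$

(ii) The heat kernels differ by at most $\varepsilon$ in $L^2(O\times O)$ for $1\le t\le2$.

Both stability theorems rest on the next result. By a *wave* we mean a smooth solution of $\partial_t^2U=\Delta_gU$ on $\mathbb R\times M$ with
$$\|U(t)\|+\|\partial_tU(t)\|+\|\Delta_gU(t)\|\le1\quad\text{for all }t .$$
Then $U_h=e^{-hL}U$ is also a wave. We say that $U$ is *$m$-small on $\Omega$* if $\|U_h\|_{L^2(\Omega)}\le e^{-m}$ for some $h\in[0,1/m]$. For $z\in M$ put
$$\mathcal D_T=\{(t,x):|t|+d(x,B(z,\rho))<T\}.$$

**Theorem 3.** Given $T_0$, there are $N,\delta_0>0$ such that the following holds for all $M\in\mathcal M$, $T\le T_0$, $0<\delta\le\delta_0$ and $m\ge\delta^{-2N}$. A wave that is $m$-small on $(-T,T)\times B(z,\rho)$ is $\delta^Nm$-small on $\mathcal D_{T-\delta}$.

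We do not optimize exponents or estimate $V_1-V_2$. Optimality is claimed only for Theorem 1.

### Method

Burq and Zuily [BZ], following Masuda [Mas], prove unique continuation for a square root $\sqrt P$ as follows. Finite propagation speed makes a wave vanish on a cylinder. The wave is continued to complex time. Harmonicity in complex time is then added to the wave equation, giving an equation with unique continuation.

We make this idea quantitative in two places. In Section 5, finite speed and holomorphic continuation turn fractional data into wave data. In Lemma 4, harmonicity in complex time controls the one term that the Carleman estimate for the wave operator cannot.

The new point is that Lemma 4 is uniform under Lorentz boosts. Consequently $O(\log(1/\delta))$ steps, each losing a fixed factor, reach within $\delta$ of the light cone.

Gaussian smoothing in time, and Carleman estimates at low time frequency, come from Robbiano [Ro] and Tataru [Ta]. The use of distance functions in Section 4 comes from the boundary control method [BK, BKL].

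## 2. Preliminaries

The constants $c,C$ are uniform over $\mathcal M$, and $\|\cdot\|_\Omega$ is the $L^2(\Omega)$ norm. We use the following facts from comparison geometry [Pe, Gr], as well as Toponogov's hinge theorem.

- Normal coordinates on $B_{20\rho}$ are uniformly bi-Lipschitz.
- Small $\delta$-balls have volume at least $c\delta^n$, and $M$ has a $\delta$-net of at most $C\delta^{-n}$ points.
- For $r=d(z,\cdot)$, we have $|\operatorname{Hess}r|\le C(g-dr^2)$ on $\{\rho/4\le r\le2\rho\}$.
- The eigenvalues satisfy $\lambda_k\ge ck^{2/n}$.

By [CY, DM], the heat kernel satisfies
$$e^{-\tau L}(x,y)\ge c\,e^{-d(x,y)^2/4\tau}\qquad(0<\tau\le1).\tag{2}$$

Let $S(t)=\cos(t\sqrt L)$, which enlarges supports by at most $|t|$. With $\gamma_h(t)=(4\pi h)^{-1/2}e^{-t^2/4h}$,
$$e^{-hL}=\int\gamma_h(t)S(t)\,dt,\qquad\int_{|t|>a}\gamma_h\le e^{-a^2/4h}.\tag{3}$$
Hence
$$\|1_Ye^{-hL}1_X\|\le e^{-d(X,Y)^2/4h}.\tag{4}$$

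For a wave, $U_h=\gamma_h*_tU$. So if $\Omega'$ lies in a time interval of bounded length, and its time translates by at most $a$ lie in $\Omega$, then
$$\|U_h\|_{\Omega'}\le\|U\|_\Omega+Ce^{-a^2/4h}.\tag{5}$$

Finally, let $F$ be holomorphic with $\|F\|\le1$ on $\{\operatorname{Re}w>0\}$. Suppose $\|F\|\le e^{-\Lambda}$ on a fixed compact segment $I$ of this half-plane. The two-constants theorem gives
$$\|F(w)\|\le\exp\big(-c_I\Lambda\operatorname{Re}w/|1+w|^2\big).\tag{6}$$
Indeed, after mapping to the unit disc, the harmonic measure of $I$ at $\zeta$ is at least $c_I(1-|\zeta|^2)$. Vector- and operator-valued $F$ are treated through matrix elements.

## 3. Unique continuation up to the light cone

### A boost-invariant local estimate

Let $r=d(z,\cdot)$, $t_*\in\mathbb R$, $r_*\in[\rho/2,3\rho/2]$ and $0<a_1,a_2\le\rho$. Put
$$A_1=\frac{(r_*-r)-(t-t_*)}{a_1},\qquad A_2=\frac{(r_*-r)+(t-t_*)}{a_2},$$
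$$\xi=\frac{A_1+A_2}2,\qquad\theta=\frac{A_2-A_1}2,\qquad q=\frac{2a_1a_2}{a_1+a_2}.$$
Let $Q_\kappa=\{|\xi|,|\theta|<\kappa\}\subset\mathbb R\times M$. For $\kappa\le1/20$ it lies in $\{\rho/4<r<2\rho\}$.

**Lemma 4.** There are $0<\kappa'<\kappa\le1/20$ and $\beta,C>0$, independent of $a_1,a_2$, with the following property. If $U$ is a wave, $m\ge C/q$ and
$$\|U\|_{Q_\kappa\cap\{\xi>3\theta^2\}}\le e^{-m},$$
then $\|U_h\|_{Q_{\kappa'}}\le e^{-\beta m}$ for $h=\beta q^2/m$.

*Proof.* We use the Lorentzian metric
$$\mathbf g=\frac{-dt^2+g}{a_1a_2}=d\xi^2-d\theta^2+\mathbf g',\qquad\mathbf g'=\frac{g-dr^2}{a_1a_2},$$
with gradient $\nabla$ and wave operator $\Box$. Its volume is a constant multiple of $dt\,dV_g$, which we use for all integrals. Tensors are measured with the Riemannian metric $d\xi^2+d\theta^2+\mathbf g'$.

Two facts give uniformity in $a_1,a_2$. First, $\operatorname{Hess}A_i=-a_i^{-1}\operatorname{Hess}r$ is bounded by $C\mathbf g'$. Second,
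$$Z:=q\partial_t=\partial_\theta+\zeta\partial_\xi,\qquad\zeta=\frac{a_1-a_2}{a_1+a_2}\in(-1,1).$$

*Step 1: a Carleman estimate.* For $\nu\ge10$ put
$$\kappa=\frac1{2\nu},\qquad\varphi=\xi+\frac\nu2\xi^2-5\theta^2,\qquad X=\nabla\varphi=(1+\nu\xi)\partial_\xi+10\theta\partial_\theta,$$
and $E=\mathbf g(X,X)$. On $Q_\kappa$,
$$|\varphi|\le\tfrac1{10},\quad X\xi\ge\tfrac12,\quad|E|\le3,\quad|Z\varphi|\le2,\quad Z^2\varphi\ge-10 .$$
Also $\operatorname{Hess}\varphi=\nu\,d\xi^2+O(1)$ and $\Box\varphi=\nu+O(1)$, uniformly in $\nu$. Write
$$\mathcal P=e^{m\varphi}\Box e^{-m\varphi}=\mathcal A-2mX-m\Box\varphi,\qquad\mathcal A=\Box+m^2E .$$
For real $v\in C_c^\infty(Q_\kappa)$, integration by parts gives
$$(\mathcal Av,-2mXv)=\int 2m\operatorname{Hess}\varphi(\nabla v,\nabla v)+2m^3\operatorname{Hess}\varphi(X,X)v^2-m\Box\varphi\,\big(\mathbf g(\nabla v,\nabla v)-m^2Ev^2\big).$$
Since $\int(\mathbf g(\nabla v,\nabla v)-m^2Ev^2)=-(\mathcal Av,v)$, this is at least
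$$2\nu m\|\partial_\xi v\|^2+\tfrac\nu2m^3\|v\|^2-\nu m\|v\|\|\mathcal Av\|-C_1m\big(\|dv\|^2+m^2\|v\|^2\big),$$
with $C_1\geq1$ independent of $\nu$. The same identity and $\partial_\theta=Z-\zeta\partial_\xi$ give
$$\|dv\|^2=\int\mathbf g(\nabla v,\nabla v)+2\|\partial_\theta v\|^2\le3m^2\|v\|^2+\|v\|\|\mathcal Av\|+4\|Zv\|^2+4\|\partial_\xi v\|^2 .$$
For large $\nu$ we obtain
$$(\mathcal Av,-2mXv)\ge\tfrac\nu4m^3\|v\|^2-4C_1m\|Zv\|^2-2\nu m\|v\|\|\mathcal Av\|.$$
Expanding $\|\mathcal Av-2mXv\|^2$ and using $|\Box\varphi|\le2\nu$ yields
$$2\|\mathcal Pv\|^2\ge\big(\tfrac\nu2m^3-12\nu^2m^2\big)\|v\|^2-8C_1m\|Zv\|^2 .$$
Fix $\nu$ large compared with $C_1$. Then for all large $m$,
$$26m^2\|v\|^2\le\|Zv\|^2+\|\mathcal Pv\|^2.\tag{7}$$
The operators are real, so (7) holds for complex $v$ too.

*Step 2: weighted bounds.* Fix a cutoff $\chi(\xi,\theta)$ supported in $Q_{\kappa/2}$ and equal to $1$ on $Q_{\kappa/3}$. Put
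$$F=\overline{Q_{\kappa/2}}\setminus Q_{\kappa/3},\qquad F'=\overline{Q_{2\kappa/3}}\setminus Q_{\kappa/6}.$$
On $Q_\kappa\cap\{\xi\le3\theta^2\}$ we have $\varphi\le0$, with equality only where $\xi=\theta=0$. Hence $\|e^{m\varphi}U\|_{Q_\kappa}\le C$. Moreover, for some fixed $b\in(0,1/4)$, the compact set $F'\cap\{\varphi\ge-b\}$ lies in $Q_\kappa\cap\{\xi>3\theta^2\}$.

Let $\chi_1(\xi,\theta)$ equal $1$ on that compact set and be supported in that open set. Write $\nabla_{t,x}$ for the gradient of $dt^2+g$, measured in that metric, so that $|\nabla_{t,x}\chi_1|\le C/q$. Integration by parts and $(\partial_t^2+\Delta_g)U=2\Delta_gU$ give
$$\|\chi_1\nabla_{t,x}U\|^2\le Cq^{-1}e^{-m}.$$
With $|U|_1=|U|+|\nabla_{t,x}U|$, it follows that
$$\|e^{m\varphi}|U|_1\|_{F'}\le Cq^{-1}e^{-bm}.$$

Let $h=\beta q^2/m$, with $\beta\le b/10$ small. The function $U_h=\gamma_h*_tU$ is entire in $t$. Put $u_y(t,x)=U_h(t+iqy,x)$. Then $\Box u_y=0$, and for $|y|\le2\beta$,
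$$|u_y|\le e^{\beta m}\gamma_h*|U|,\qquad|u_y|_1\le e^{\beta m}\gamma_h*|U|_1 .$$

Consider a time shift by $q\tau$ with $|\tau|\le\kappa/6$. It maps $Q_{\kappa/2}$ into $Q_\kappa$ and $F$ into $F'$, and it changes $\varphi$ by at most $2|\tau|$. We have
$$\int e^{2m|\tau|}\gamma_{\beta/m}(\tau)\,d\tau\le2e^{4\beta m}.$$
Larger shifts contribute at most $Ce^{m/10-\kappa^2m/(144\beta)}$ to the weighted norms of the convolutions. This is at most $Ce^{-m}$ if $\beta$ is small. Minkowski's inequality now gives, for $|y|\le2\beta$,
$$\|\chi e^{m\varphi}u_y\|\le Ce^{5\beta m},\qquad\|e^{m\varphi}|u_y|_1\|_F\le Cq^{-1}e^{-5\beta m}.\tag{8}$$

*Step 3: harmonicity in complex time.* Let $w=\chi e^{m\varphi}$ and $\mathcal N(y)=\|wu_y\|^2$. Holomorphy gives $(\partial_y^2+Z^2)|u_y|^2=4|Zu_y|^2$. Integrating by parts,
$$\mathcal N''(y)=4\|Z(wu_y)\|^2+2\int\big(wZ^2w-(Zw)^2\big)|u_y|^2 .$$
Here
$$wZ^2w-(Zw)^2=mw^2Z^2\varphi+e^{2m\varphi}\big(\chi Z^2\chi-(Z\chi)^2\big).$$
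The function $\mathcal P(wu_y)=e^{m\varphi}[\Box,\chi]u_y$ is supported in $F$ and bounded by $Ce^{m\varphi}|u_y|_1$. So (7) and (8) imply
$$\mathcal N''\ge100m^2\mathcal N-Cq^{-2}e^{-10\beta m}\quad\text{on }[-2\beta,2\beta].$$
By the maximum principle and (8),
$$\mathcal N(0)\le\frac{\max_\pm\mathcal N(\pm2\beta)}{\cosh(20\beta m)}+Cq^{-2}e^{-10\beta m}\le Cq^{-2}e^{-10\beta m}.$$
Choose $\kappa'\le\kappa/3$ so that $\varphi\ge-\beta$ on $Q_{\kappa'}$. Then $\|U_h\|_{Q_{\kappa'}}\le Cq^{-1}e^{-4\beta m}\le e^{-\beta m}$. ∎

### Iteration

For the rest of this section, $\delta$ is small and $m$ exceeds a sufficiently large fixed power of $1/\delta$.

We use the following *patching rule*. Suppose $U$ is $\mu$-small, with $\mu\ge\delta^{-5}$, on each of at most $\delta^{-C}$ sets $\Omega_i$. Suppose the time translates of $\Omega_i'$ by at most $c\delta$ lie in $\Omega_i$. Then $U$ is $\delta^3\mu$-small on $\bigcup\Omega_i'$. To see this, use (5) to raise every smoothing parameter to $1/\mu$, and sum.

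**Lemma 5.** Let $\delta\le\ell\le\rho/2$ and $\ell<T\le T_0$. A wave that is $m$-small on $(-T,T)\times B(z,\rho)$ is $\delta^Cm$-small on $(-T+\ell,T-\ell)\times B(z,\rho+\ell-\delta)$.

*Proof.* Smoothing parameters add, so we may assume that $U$ itself has norm at most $e^{-m}$ on the first cylinder.

Fix $|t_0|\le T-\ell$. On the diamond $|\rho-r|+|t-t_0|<\ell$, define coordinates $P=(P_1,P_2)\in\mathbb R^2$ by
$$(\rho-r)-(t-t_0)=\ell\tanh P_1,\qquad(\rho-r)+(t-t_0)=\ell\tanh P_2 .$$
We identify subsets of $\mathbb R^2$ with their preimages in $\mathbb R\times M$. Let $|P|$ be the maximum norm, $\mathcal Q(P,\eta)$ the open square of radius $\eta$, and $\Sigma(P)=P_1+P_2$. The half-plane $\{\Sigma>0\}$ lies in the first cylinder.

To each $P$ attach the setting of Lemma 4, with $(t_*,r_*)$ the point $P$ and $a_i=\ell/\cosh^2P_i$. Then
$$\ell e^{-2|P|}\le q(P)\le\ell,\qquad q(P')\le e^{2|P-P'|}q(P).$$
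A point $P'$ with coordinates $|A_i|\le1/10$ satisfies
$$P_i'-P_i=\frac12\log\frac{1+(1-\tanh P_i)A_i}{1-(1+\tanh P_i)A_i},\qquad|P_i'-P_i-A_i|\le2A_i^2 .$$
In particular $\Sigma(P')-\Sigma(P)\ge2\xi-4\xi^2-4\theta^2$. So there is a fixed $\eta\in(0,1)$ such that, for all $P$:

- $Q_\kappa\cap\{\xi>3\theta^2\}$ lies in $\mathcal H(P):=\{P':|P'-P|\le1,\ \Sigma(P')\ge\Sigma(P)\}$;
- $\mathcal Q(P,2\eta)\subset Q_{\kappa'}$;
- time translates of $\mathcal Q(P,\eta/2)$ by at most $cq(P)$ lie in $\mathcal Q(P,\eta)$.

Call $P$ *$\mu$-good* if $\|U_h\|_{\mathcal Q(P,\eta)}\le e^{-\mu}$ for some $0\le h\le q(P)^2/\mu$.

*Claim.* There is $c_1\in(0,1)$ such that, if $\mu\ge C/q(P)$ and all points of $\mathcal H(P)$ are $\mu$-good, then all points of $\mathcal Q(P,\eta)$ are $c_1\mu$-good.

Indeed, $h_1=e^4q(P)^2/\mu$ dominates the smoothing parameters of all points of $\mathcal H(P)$. Cover $\mathcal H(P)$ by boundedly many squares $\mathcal Q(P',\eta/2)$ centred in it. By (5), $\|U_{h_1}\|_{\mathcal H(P)}\le e^{-c\mu}$. Lemma 4, applied to $U_{h_1}$, gives $\|U_h\|_{\mathcal Q(P,2\eta)}\le e^{-\beta c\mu}$ for some $h\le Cq(P)^2/\mu$. This proves the claim.

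Points with $\Sigma\ge2\eta$ are $m$-good. Apply the claim at $P+(\eta/2,\eta/2)$ and induct on $k$. Every $P$ with
$$\Sigma(P)\ge(2-k)\eta,\qquad|P|\le R-2k$$
is then $c_1^km$-good, provided $c_1^km\ge Ce^{2R}/\ell$. Take
$$k=\lceil2+2\eta^{-1}\log(1/\delta)\rceil,\qquad R=2k+\log(1/\delta).$$
The proviso holds when $m$ exceeds a fixed power of $1/\delta$. Hence every $P$ with $|P|\le\log(1/\delta)$ is $\delta^Cm$-good.

This includes the points $(t_0,r)$ with $\rho\le r\le\rho+\ell-\delta$. At these points $a_1=a_2\ge\delta$, so $\mathcal Q(P,\eta)$ contains a $(t,r)$-square of radius $c\delta$. Vary $t_0$ and $r$, and patch these squares together with the original cylinder. ∎

*Proof of Theorem 3.* Let $(t,x)\in\mathcal D_{T-\delta}$. Choose $z'$ with
$$d(z',x)\le\rho-\delta/4,\qquad d(z,z')\le d(x,B(z,\rho))+\delta/4 .$$
Divide a minimizing geodesic from $z$ to $z'$ into $J=\lceil4D/\rho\rceil$ equal parts. Apply Lemma 5 $J$ times, with $\delta'=\delta/(4J)$ in place of $\delta$ and $\ell=d(z,z')/J+\delta'$. Each application moves the centre of the ball of radius $\rho$ to the next division point.

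The total loss of time is at most $d(x,B(z,\rho))+\delta/2$. Since $J$ is fixed, $U$ is $\delta^Cm$-small on $(t-\delta/2,t+\delta/2)\times B(x,\delta/4)$. Patch over a $\delta/8$-net of $\mathcal D_{T-\delta}$ and take $N$ large. ∎

## 4. From wave data to geometry

Put $T_0=2D+2$ and $\omega=B_{9\rho}$. Let $\mathsf r_j:L^2(M_j)\to L^2(\omega,dx)$ be restriction. For a bounded function $F$, write
$$\langle\!\langle F(L)\rangle\!\rangle=\mathsf r_1F(L_1)\mathsf r_1^*-\mathsf r_2F(L_2)\mathsf r_2^* .$$

**Proposition 6.** If $m$ is large and
$$\|\langle\!\langle e^{-2L/m}S(t)\rangle\!\rangle\|\le e^{-m}\quad\text{for }|t|\le3T_0,\tag{9}$$
then $d_{GH}(M_1,M_2)\le Cm^{-1/(4N+20)}$.

Define $\delta$ by $m=\delta^{-2N-10}$, and put $H_j=e^{-\delta^6L_j}$. Call a quantity *negligible* if its norm is $O(e^{-c\delta^{-4}})$. We need two lemmas.

**Lemma 7.** Let $\|f\|\le2$ and $T\le T_0$. If
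$$\|e^{-L_j/m}S_j(t)f\|_{(-T,T)\times B(z,\rho)}\le Ce^{-\delta^2m/4},$$
then $H_jf$ is negligible on $\{d_j(\cdot,B(z,\rho))<T-2\delta\}$.

*Proof.* The wave $(6m)^{-1}e^{-L_j/m}S_j(t)f$ is $\delta^3m$-small on the cylinder. By Theorem 3 there is $h\le2\delta^7$ with
$$\|e^{-hL_j}S_j(t)f\|_{\mathcal D_{T-\delta}}\le6m\,e^{-\delta^{-7}}.$$
Write $H_jf=\int\gamma_{\delta^6-h}(t)e^{-hL_j}S_j(t)f\,dt$. Use Cauchy–Schwarz for $|t|<\delta$ and (3) for $|t|\ge\delta$. ∎

**Lemma 8.** Let $a$ be small, $a^2\le\tau\le1$, $x,y\in M_1$ and $X,Y\subset M_2$. Suppose
$$\|1_{B(y,a)}e^{-\tau L_1}1_{B(x,a)}\|\le C\|1_Ye^{-a^2L_2}1_X\|+Ce^{-(D+1)^2/4a^2}.$$
Then $X$ and $Y$ are nonempty, and $d_2(X,Y)\le d_1(x,y)+a^{2/3}$.

*Proof.* By (2), the left side is at least $ca^ne^{-(d_1(x,y)+2a)^2/4a^2}$. This absorbs the last term. Then (4) gives $d_2(X,Y)^2\le(d_1(x,y)+2a)^2+Ca^2\log(1/a)$. ∎

*Proof of Proposition 6.*

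*Step 1: distances near the base point.* By (3) and (9),
$$\|\langle\!\langle e^{-\delta^4L}\rangle\!\rangle\|\le Ce^{-T_0^2/4\delta^4}.$$
For $x,y\in B_{7\rho}$, apply Lemma 8 with $a=\delta^2$, taking for $X,Y$ the same two balls viewed in $M_2$. Then exchange the manifolds. We get
$$|d_1-d_2|\le\delta\quad\text{on }B_{7\rho}\times B_{7\rho}.\tag{10}$$

*Step 2: an approximate intertwiner.* Define $W_j:L^2((-T_0,T_0)\times\omega)\to L^2(M_j)$ through its adjoint,
$$(W_j^*f)(t)=\mathsf r_je^{-L_j/m}S_j(t)f .$$
The product formula for cosines and (9) give
$$\|W_1^*S_1(t)W_1-W_2^*S_2(t)W_2\|\le Ce^{-m}\qquad(|t|\le T_0).$$
Put
$$\lambda=e^{-m/4},\quad\Gamma_j=W_j^*W_j,\quad Y=(\Gamma_1+\lambda^2)^{-1}W_1^*,\quad\Pi=W_1Y,\quad\mathcal T=W_2Y .$$
Then $\|Y\|\le1/(2\lambda)$ and $0\le\Pi\le1$. Hence
$$\|\mathcal T^*S_2(t)\mathcal T-\Pi S_1(t)\Pi\|\le C\lambda^2\qquad(|t|\le T_0),\tag{11}$$
and in particular $\|\mathcal T\|\le2$. Each of the operators
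$$\begin{aligned}W_1^*(1-\Pi)&=\lambda^2Y,\\ W_2^*\mathcal T-W_1^*&=(\Gamma_2-\Gamma_1-\lambda^2)Y,\\ W_1^*\mathcal T^*-W_2^*&=-\lambda^2(\Gamma_1+\lambda^2)^{-1}W_2^*\end{aligned}\tag{12}$$
has norm at most $C\lambda$. For the third, multiply by the adjoint and use $\|\Gamma_2-\Gamma_1\|\le C\lambda^4$.

By the first line of (12) and Lemma 7, with $z=p_1$ and $T=T_0$, the operator $H_1(1-\Pi)$ is negligible.

*Step 3: localization.* For $z\in B_{5\rho}$ put $e_j(x,z)=(d_j(x,z)-\rho)_+$. Let $4\delta<a\le D+1$, and let $f$ be a unit vector supported in $\{e_1(\cdot,z)\ge a\}$.

By (10), the $d_2$-ball of radius $\rho$ about $z$ is at $d_1$-distance at least $a-\delta$ from $\operatorname{supp}f$. By finite speed and (3), the norm of $e^{-L_1/m}S_1(t)f$ on that ball is at most $e^{-\delta^2m/4}$ for $|t|\le a-2\delta$. By (12), Lemma 7 applies to $\mathcal Tf$.

The same argument works for $\mathcal T^*$. Thus both
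$$1_{\{e_2(\cdot,z)<a-4\delta\}}H_2\mathcal T\,1_{\{e_1(\cdot,z)\ge a\}}\qquad\text{and}\qquad1_{\{e_2(\cdot,z)\ge a\}}\mathcal TH_1\,1_{\{e_1(\cdot,z)<a-4\delta\}}$$
are negligible.

Put $\mathcal K=H_2\mathcal TH_1$. By (4), $H_j$ enlarges supports by at most $\delta$, up to a negligible error. So for each $x\in M_1$ the operator
$$1_{\{|e_2(\cdot,z)-e_1(x,z)|>6\delta\}}\,\mathcal K\,1_{B(x,\delta)}$$
is negligible. Define
$$\mathcal R=\{(x,x')\in M_1\times M_2:|e_1(x,z)-e_2(x',z)|\le8\delta\ \text{ for all }z\in B_{5\rho}\},$$
with fibres $\mathcal R_x\subset M_2$. It contains $(p_1,p_2)$. Summing over a set of $O(\delta^{-n})$ points $z$ that is a $\delta$-net for both metrics, we find that
$$1_{M_2\setminus\mathcal R_x}\,\mathcal K\,1_{B(x,\delta)}\ \text{ is negligible.}\tag{13}$$

*Step 4: the fibres have diameter at most $C\sqrt\delta$.* Let $x',y'\in\mathcal R_x$. Choose $z_0\in\overline{B_{3\rho}}$ with $d_2(z_0,x')\ge3\rho$. Let $z_1$ lie at distance $\rho$ from $z_0$ on a minimizing geodesic to $x'$. Since $e_2(x',z_i)\ge\rho$, we have $|d_2(x',z_i)-d_2(y',z_i)|\le16\delta$ for $i=0,1$. Hence
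$$d_2(z_0,y')\ge\rho+d_2(z_1,y')-32\delta .$$

Let $\vartheta$ be the angle at $z_1$ between that geodesic and a minimizing geodesic to $y'$. The sides issuing from $z_1$ have lengths in $[\rho,D]$. Toponogov's hinge theorem therefore gives
$$d_2(z_0,y')\le\rho+d_2(z_1,y')-c\vartheta^2,\qquad d_2(x',y')\le16\delta+C\vartheta .$$
So $\vartheta\le C\sqrt\delta$ and $d_2(x',y')\le C\sqrt\delta$.

*Step 5: distortion.* By (3), (11) and the negligibility of $H_1(1-\Pi)$,
$$\|\mathcal K^*e^{-\delta^2L_2}\mathcal K-e^{-(\delta^2+4\delta^6)L_1}\|\le Ce^{-(D+1)^2/4\delta^2}.$$
Together with (13), this is the hypothesis of Lemma 8 with $a=\delta$ and the sets $\mathcal R_x,\mathcal R_y$. So all fibres are nonempty. By Step 4,
$$d_2(x',y')\le d_1(x,y)+C\sqrt\delta\qquad\text{for }(x,x'),(y,y')\in\mathcal R .$$
Both (9) and the definition of $\mathcal R$ are symmetric in the two manifolds. Hence $\mathcal R$ is a correspondence with distortion at most $C\sqrt\delta$. ∎

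## 5. Proofs of the stability theorems

Put $\Lambda=|\log\varepsilon|$. We may assume $\Lambda$ is large, since $d_{GH}\le D$. It suffices to prove (9) with $m$ at least a fixed positive power of $\Lambda$.

**Lemma 9.** Let $m$ be large and $0\le\tau_0\le1/m$. If
$$\|\langle\!\langle e^{-\tau_0L}(L+y^2)^{-1}\rangle\!\rangle\|\le Ce^{-m^4}\quad\text{for }2\le y\le4,$$
then (9) holds.

*Proof.* The function $F(y)=y\langle\!\langle e^{-\tau_0L}(L+y^2)^{-1}\rangle\!\rangle$ is bounded and holomorphic for $\operatorname{Re}y>1$. By (6),
$$\|F(2+i\eta)\|\le Ce^{-cm^4/(1+\eta^2)}.$$
With $\tau=2/m-\tau_0\ge1/m$, the residue theorem and the spectral theorem give
$$\langle\!\langle e^{-2L/m}S(t)\rangle\!\rangle=\frac1{\pi i}\int_{\operatorname{Re}y=2}e^{\tau y^2}\cosh(ty)F(y)\,dy .$$
The part $|\eta|\le2m$ is $O(me^{-cm^2})$, and the rest is $O(e^{-4m})$. ∎

### Proof of Theorem 2

(i) Expand $\langle\!\langle e^{-2L/m}S(t)\rangle\!\rangle$ in eigenfunctions and truncate at $J=\lfloor\varepsilon^{-1/2}\rfloor$. The multiplier is uniformly bounded and Lipschitz as a function of $\sqrt\lambda$. So the norm is at most $CJ\varepsilon+Ce^{-cJ^{2/n}/m}$. Thus (9) holds with $m=\Lambda/4$.

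(ii) By (6), $\|\langle\!\langle e^{-tL}\rangle\!\rangle\|\le Ce^{-c\Lambda t/(1+t)^2}$ for all $t>0$. Hence, for $y\ge2$,
$$\|\langle\!\langle e^{-L/m}(L+y^2)^{-1}\rangle\!\rangle\|\le C\int_0^\infty e^{-4t-c\Lambda/(m(1+t)^2)}\,dt\le Ce^{-c(\Lambda/m)^{1/3}}.$$
Lemma 9 applies with $m=\Lambda^{1/14}$. ∎

### Proof of Theorem 1(a)

For a pair $u_j\in L^2(M_j)$, write $[u]=u_1-u_2$ on $O$.

Let $\phi\in L^2(\omega)$ and $|t|\le\rho$. By finite speed, $S_1(t)\phi=S_2(t)\phi$, and this function vanishes outside $O$. By duality, $\|[S(t)u]\|_\omega\le\|[u]\|_O$. Since $(L+y^2)^{-1}=y^{-1}\int_0^\infty e^{-yt}S(t)\,dt$, we get
$$\|[(L+y^2)^{-1}u]\|_\omega\le\|[u]\|_O+e^{-\rho y}(\|u_1\|+\|u_2\|)\qquad(y\ge1).\tag{14}$$

In the sector $|\arg z|<3\pi/4$, consider the holomorphic family
$$\Psi_z(L)=\frac{L^s-z^{2s}}{L-z^2}.$$
The function $(k^{2s}-z^{2s})/(k^2-z^2)$ has a removable singularity at $z=k$. It is continuous on $\{k\ge0,\ |\arg z|\le3\pi/4\}$ away from $(0,0)$, and homogeneous of degree $2s-2$. Hence $\|\Psi_z(L)\|\le C|z|^{2s-2}$.

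We use the following *continuation principle*. Let $F$ be holomorphic in the sector, with $\|F(z)\|\le C(|z|^{-2}+|z|^2)$. Suppose $\|F(iy)\|\le e^{-c\mu}$ for $\mu\le y\le2\mu$, with $\mu$ large. Then
$$\|F(\pm iy)\|\le e^{-\mu^{1/4}}\quad\text{for }2\le y\le4 .$$
Indeed, apply (6) to the bounded function $z^2(1+z)^{-4}F(z)$ in the variable $w=(z/\mu)^{2/3}$. At the target points $\operatorname{Re}w\ge c\mu^{-2/3}$, which gives the bound $Ce^{-c\mu^{1/3}}$.

*Step 1.* Let $f\in L^2(O)$ be a unit vector and $u_j=G_jf$. Since $L_j^su_j=f-V_ju_j$, the norms of $u_j$ and $L_j^su_j$ are bounded, and
$$\|[u]\|_O+\|[L^su]\|_O\le C\varepsilon .$$
The function $F(z)=[\Psi_z(L)u]\in L^2(\omega)$ satisfies
$$F(\pm iy)=[(L+y^2)^{-1}L^su]-e^{\pm i\pi s}y^{2s}[(L+y^2)^{-1}u].$$
By (14), the continuation principle applies with $\mu=\Lambda$. Subtract the two signs and use $\sin\pi s\ne0$. With $\Lambda_1=\Lambda^{1/4}$, this gives
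$$\|[(L+y^2)^{-1}Gf]\|_\omega\le Ce^{-\Lambda_1}\qquad(2\le y\le4).\tag{15}$$

*Step 2.* To remove $G_j$ we transpose, as in the uniqueness proof of [FKU]. Fix $y_0\in[2,4]$ and a unit vector $f\in L^2(\omega)$. Put
$$v_j=(L_j+y_0^2)^{-1}f,\qquad w_j=G_jv_j .$$
Both inverses are symmetric for the bilinear pairing $\int uv\,dV_{g_j}$. So (15) gives $\|[w]\|_O\le Ce^{-\Lambda_1}$. Since $L_j^sw_j-v_j=-V_jw_j$, the same bound holds for $[L^sw-v]$.

Now set
$$F(z)=(z^2+y_0^2)[\Psi_z(L)w]+[v]\in L^2(\omega).$$
The resolvent identity gives
$$F(iy)=(y_0^2-y^2)\big[(L+y^2)^{-1}\big(L^sw-v-(iy)^{2s}w\big)\big]+\big[(L+y^2)^{-1}f\big].$$
By (14) and $[f]=0$, the continuation principle applies with $\mu=\Lambda_1$. Since $F(iy_0)=[v]$, we conclude that
$$\|[(L+y_0^2)^{-1}f]\|_\omega\le e^{-\Lambda^{1/16}}.$$
Lemma 9 gives (9) with $m=\Lambda^{1/64}$, and Proposition 6 gives (1). ∎

## 6. Optimality: proof of Theorem 1(b)

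We use Mandache's entropy method [Man].

*Many separated manifolds.* Fix a smooth metric $dr^2+f_0(r)^2g_{S^{n-1}}$ on $S^n$, with $0\le r\le13$ and base point $r=0$. Choose it so that $f_0(r)=r$ for $r\le1/2$ and $f_0=1$ on $[2,11]$. Fix $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le1=\psi(0)$.

For a large integer $J$, put $\delta=1/(2J)$ and $r_i=6+(2i-1)\delta$. For $I\subset\{1,\dots,J\}$, let $M_I$ have the profile
$$f_I=f_0-\frac{\delta^2}{10}\sum_{i\in I}\psi\Big(\frac{r-r_i}\delta\Big).$$
The curvatures and diameters are uniformly bounded, and the volumes are bounded below. By Cheeger's injectivity radius estimate [Pe], all $M_I$ lie in one class $\mathcal M$ with $20\rho\le1/2$. They are Euclidean on $B_{20\rho}$.

If $i\in I$, the distance sphere $\{r=r_i\}$ has diameter at most $\pi(1-\delta^2/10)$ in $M_I$. If $i\notin I$, its diameter is at least $\pi$. To see this, consider a curve joining antipodal points of that sphere.

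- If it stays in $\{|r-r_i|\le\delta\}$, its length is at least $\pi$.
- If it leaves $\{2\le r\le11\}$, its length is at least $8$.
- Otherwise its length is at least $\big(4\delta^2+\pi^2(1-\delta^2/10)^2\big)^{1/2}\ge\pi$.

A pointed correspondence of distortion $\eta$ changes these diameters by at most $3\eta$. Hence
$$d_{GH}(M_I,M_{I'})\ge cJ^{-2}\qquad(I\ne I').\tag{16}$$

*Few distinguishable data.* Let
$$D_I=1_O(L_I^s+1)^{-1}1_O-1_O(L_\emptyset^s+1)^{-1}1_O .$$
The function $(1+\lambda^s)^{-1}$ is completely monotone and equals $1$ at $0$. By Bernstein's theorem it is an average of the functions $e^{-t\lambda}$ against a probability measure.

For a unit vector $f\in L^2(O)$, extend $v=e^{-tL_I}f-e^{-tL_\emptyset}f$ by zero to $t<0$. It solves the Euclidean heat equation on $\mathbb R\times B_{20\rho}$, with $\|v(t)\|\le2$. Interior estimates give $|\partial_x^\alpha v|\le C^{|\alpha|+1}|\alpha|!$ on $O$, uniformly in $t$. The same bounds therefore hold for $D_If$.

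Fix a sufficiently fine partition of $O$. Let $\Pi_k$ be the orthogonal projection onto piecewise polynomials of degree less than $k$; its rank is at most $Ck^n$. Taylor's theorem and the self-adjointness of $D_I$ give
$$\|D_I-\Pi_kD_I\Pi_k\|\le Ce^{-k}.$$
The operators $\Pi_kD_I\Pi_k$ lie in a ball of radius $2$ in a space of dimension at most $Ck^{2n}$. So the $D_I$ are covered by $\exp(Ck^{2n+1})$ balls of radius $Ce^{-k}$.

Take $J=\lceil C'k^{2n+1}\rceil$ with $C'$ large. Among the $2^J$ sets $I$, two then have data within $\varepsilon_k=Ce^{-k}$ of each other. By (16), the corresponding manifolds satisfy
$$d_{GH}\ge c|\log\varepsilon_k|^{-(4n+2)}.$$
Letting $k\to\infty$ proves the claim. ∎
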